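\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\vp}{\varphi}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title[$F$-Regular Noetherian UFDs]{Not Every $F$-Regular Noetherian UFD is Strongly $F$-Regular}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every prime $p$ and every $d \geq 5$, there is a Cohen--Macaulay local unique factorization domain of characteristic $p$ and dimension $d$ that is $F$-regular but not strongly $F$-regular. These rings are not excellent. In addition, we characterize the completions of $F$-regular local rings and of strongly $F$-regular local rings, and we show that the two classes are different.
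\end{abstract}

\maketitle

\section{Introduction}

Tight closure singles out a class of mild singularities in prime characteristic, but it offers more than one way to define that class. Following Hochster and Huneke \cite{HH90}, a Noetherian ring is \emph{weakly $F$-regular} if all of its ideals are tightly closed, and it is \emph{$F$-regular} if all of its localizations are weakly $F$-regular. In 1989 \cite{HH89}, the same authors introduced \emph{strongly $F$-regular} rings, which are defined by a splitting condition on the Frobenius map. They first worked with rings for which the Frobenius map is finite, and the definition extends to other Noetherian rings when splitting is replaced by purity (see \cite{HH94} and \cite{AHP}). Every strongly $F$-regular ring is $F$-regular. This article concerns the converse: ``Is every $F$-regular Noetherian ring strongly $F$-regular?''

The expected answer has been yes, and there is a good deal of evidence for it. Hochster and Huneke settled the Gorenstein case. Under standard finiteness hypotheses, Williams \cite{Williams} treated rings of dimension at most three in 1995, MacCrimmon \cite{MacCrimmon} treated rings that are $\mathbb{Q}$-Gorenstein on the punctured spectrum in 1996, and Lyubeznik and Smith \cite{LySm} treated positively graded algebras over a field in 1999. These theorems need only weak $F$-regularity. In 2022, Aberbach and Polstra \cite{AP} used the hypothesis on localizations to go one dimension further. They showed that $F$-regular rings of dimension four that are essentially of finite type over a field of characteristic $p>5$ are strongly $F$-regular. Aberbach, Huneke, and Polstra \cite{AHP} then showed that, for excellent rings of any dimension, the implication would follow from the conjectured finite generation of anticanonical algebras of strongly $F$-regular rings.

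Outside the class of excellent rings, tight closure is known to behave less well. Loepp and Rotthaus \cite{LR} showed in 2001 that it need not commute with completion. Loepp and Simpson \cite{LS} constructed weakly $F$-regular rings that are not catenary, as well as $F$-regular unique factorization domains whose completions are not weakly $F$-regular. The latter rings are Gorenstein, however, and so they are strongly $F$-regular. To our knowledge, no $F$-regular Noetherian ring of any kind has been shown to fail strong $F$-regularity.

In Theorem \ref{Main}, we answer the question in the negative in every prime characteristic. For each $d \geq 5$, we construct a $d$-dimensional $F$-regular local ring $A$ that is not strongly $F$-regular. The ring $A$ is Cohen--Macaulay, it is a unique factorization domain, and it is strongly $F$-regular at every nonmaximal prime ideal. At the maximal ideal the failure is total, in that the required purity condition fails for \emph{every} nonunit. We stress that $A$ is not excellent. The conjecture is often stated for excellent rings only, and we do not settle that version.

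We also determine which complete local rings are completions of $F$-regular rings and which are completions of strongly $F$-regular rings (Theorem \ref{Characterization}). The closest earlier results are in \cite{LS}. They give sufficient conditions for a complete local ring to be the completion of a weakly $F$-regular domain and, when it is Gorenstein, of an $F$-regular unique factorization domain. We remove the Gorenstein hypothesis and give conditions that are both necessary and sufficient.

Our plan is the one that Colbert and Loepp \cite{CL} use to embed finite posets into prime spectra. They first produce the desired behavior by gluing, with no concern for factorization. They then use Heitmann's method \cite{Hei93} to find a subring that is a unique factorization domain, has the same completion, and retains that behavior. In our setting, the behavior to be retained is the presence of an element that can be split off by Frobenius modulo every power of the maximal ideal, but cannot be split off exactly.

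We informally describe where this element comes from. Consider the Laurent monomials $z_n = t^{n^2}y^nz$ for $n \in \mathbb{Z}$. There are involutions $\sigma$ and $\tau$ that fix $t$ and link these monomials in an infinite chain
$$z_0 \overset{\tau}{\longleftrightarrow} z_1 \overset{\sigma}{\longleftrightarrow} z_{-1} \overset{\tau}{\longleftrightarrow} z_2 \overset{\sigma}{\longleftrightarrow} z_{-2} \overset{\tau}{\longleftrightarrow} \cdots.$$
We pinch a toric ring along two faces, using $\sigma$ on one and $\tau$ on the other. A splitting of $t$ must then be given by a Laurent polynomial that is invariant under both involutions, and such a polynomial involves only $t$. We glue on a second component that rules out these polynomials. The series $(1-\sum_n z_n)/t$ would meet all of the requirements if it were a polynomial. Its truncation at $|n| \leq r$ has degree $r$ in $y$ and is invariant up to an error of order about $r^2$ in $t$. Because $r^2$ grows faster than $r$, the truncations give splittings to arbitrarily high order. The symmetry used here is the classical functional equation of the Jacobi theta series. The use of gluing to restrict pluricanonical sections also appears in work of Koll\'ar \cite{Kollar}.

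In Section \ref{Prelims}, we express weak and strong $F$-regularity in terms of the completion. We build the glued ring in Section \ref{Pinching} and study its splittings in Section \ref{Splittings}. The unique factorization domain is constructed in Section \ref{UFDSection}, and Section \ref{MainResults} contains the main results.

\vspace{.2cm}

\noindent {\bf Notation.} Rings are commutative and have prime characteristic $p$, and $q=p^e$ with $e \geq 1$. A quasi-local ring is a ring with a unique maximal ideal, and a local ring is a Noetherian quasi-local ring. We abbreviate unique factorization domain by UFD. For an ideal $I$, the ideal $I^{[q]}$ is generated by the $q$th powers of the elements of $I$. We write $F^e_*R$ for $R$ regarded as a module over itself through the $q$th power map. An additive map $\vp$ from $R$ to an $R$-module is \emph{$p^{-e}$-linear} if $\vp(a^qb)=a\vp(b)$ for all $a,b \in R$. Equivalently, $\vp$ is an $R$-linear map on $F^e_*R$.

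\section{Preliminaries}\label{Prelims}

We begin by recalling the definitions. Let $A$ be a Noetherian domain and let $I$ be an ideal of $A$. An element $x$ is in the \emph{tight closure} $I^*$ if there is a nonzero $c \in A$ such that $cx^q \in I^{[q]}$ for all $q \geq q_0$, for some $q_0$. We may require this for all $q$: this is clear if $I=(0)$, and otherwise we multiply $c$ by a nonzero element of $I^{[q_0]}$. The ring $A$ is weakly $F$-regular if $I^*=I$ for all $I$. Membership in a tight closure persists under localization, and so $A$ is $F$-regular if and only if $A_P$ is weakly $F$-regular for every prime ideal $P$.

A local domain $A$ is \emph{strongly $F$-regular} if, for every nonzero $c \in A$, there is an $e$ such that the $A$-linear map $A \to F^e_*A$ sending $1$ to $c$ is pure. Tensoring this map with $A/I$ shows that such a ring is weakly $F$-regular. We use two facts from \cite[Section 5 and Proposition 8.7]{HH90}. A weakly $F$-regular local ring $A$ is a normal domain, and $0$ is tightly closed in every finitely generated $A$-module $W$. The second fact implies that, for nonzero $c \in A$ and nonzero $\eta \in W$, there is an $e$ with $c \otimes \eta \neq 0$ in $F^e_*A \otimes_A W$.

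\begin{definition}
Let $(T,M)$ be a complete local ring and let $c \in T$. We say that $c$ \emph{splits} if there are an $e$ and a $p^{-e}$-linear map $\vp: T \to T$ with $\vp(c)=1$. We say that $c$ \emph{splits to every order} if, for every $N \geq 1$, there are an $e$ and a $p^{-e}$-linear map $\vp:T \to T/M^N$ with $\vp(c)=1$.
\end{definition}

In both cases it is enough for $\vp(c)$ to be a unit. When the Frobenius map is finite and split, the elements that do not split form the splitting prime of Aberbach and Enescu \cite{AE}. The following lemma is a standard application of Matlis duality.

\begin{lemma}\label{criterion}
Let $(T,M)$ be a complete local ring, and in (1) and (2) let $A$ be a local domain with completion $T$.
\begin{enumerate}
\item An element $c \in A$ splits in $T$ if and only if the map $A \to F^e_*A$ sending $1$ to $c$ is pure for some $e$.
\item $A$ is weakly $F$-regular if and only if every nonzero element of $A$ splits to every order in $T$.
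\item If some element of $T$ splits to every order, then $1$ splits.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E$ be the injective hull of $T/M$ and let $\eta$ generate its socle. For a proper ideal $\mathfrak{b}$ of $T$, put $W=(0:_E \mathfrak{b})$. Then
$$\Hom_T(F^e_*T \otimes_T W, E) \cong \Hom_T(F^e_*T, \Hom_T(W,E)) \cong \Hom_T(F^e_*T, T/\mathfrak{b}),$$
and the homomorphism corresponding to $\vp:F^e_*T \to T/\mathfrak{b}$ sends $c \otimes \eta$ to $\vp(c)\eta$. Hence
\begin{equation}\label{dual}
c \otimes \eta \neq 0 \mbox{ in } F^e_*T \otimes_T W \iff \vp(c)=1 \mbox{ for some $p^{-e}$-linear } \vp: T \to T/\mathfrak{b}.
\end{equation}
Let $E_N=(0:_E M^N)$. We have $F^e_*A \otimes_A E_N = F^e_*T \otimes_T E_N$ because $E_N$ has finite length, and by taking direct limits the same holds for $E$.

(1) A map from $A$ to an $A$-module is pure if and only if it remains injective after tensoring with $E$ \cite[Proposition 6.11]{HR}. Injectivity can be tested on $\eta$, so the claim is (\ref{dual}) with $\mathfrak{b}=(0)$.

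(2) If $A$ is weakly $F$-regular, then $0$ is tightly closed in each $E_N$, and we apply (\ref{dual}) with $\mathfrak{b}=M^N$. Conversely, suppose $cx^q \in I^{[q]}$ for all $q$, where $c$ splits to every order. Applying a map $\vp:T \to T/M^N$ with $\vp(c)=1$ gives $x \in IT+M^N$. This holds for all $N$, and so $x \in IT \cap A=I$.

(3) By (\ref{dual}), for each $N$ there is an $e$ such that $1 \otimes \eta \neq 0$ in $F^e_*T \otimes E_N$. It follows that $1 \otimes \eta \neq 0$ in $F^1_*T \otimes E_N$ for all $N$, and therefore in $F^1_*T \otimes E$. Now use (\ref{dual}) with $\mathfrak{b}=(0)$.
\end{proof}

An ideal $\mathfrak{a}$ of $T$ is \emph{compatible} if $\vp(\mathfrak{a}) \subseteq \mathfrak{a}$ for all $e$ and all $p^{-e}$-linear maps $\vp:T \to T$ (see \cite{Schwede}). Our UFD will avoid the nonmaximal compatible prime ideals, and so we need the known fact that there are only finitely many.

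\begin{lemma}\label{finite}
Let $T$ be a complete local ring in which $1$ splits. Then $T$ has finitely many compatible ideals. Each of them is radical, and its minimal prime ideals are compatible.
\end{lemma}

\begin{proof}
Let $\mathfrak{a}$ be compatible. By iterating a splitting of $1$, we obtain, for arbitrarily large $q$, maps sending $a^q$ to $a$ for all $a \in T$. Thus $\mathfrak{a}$ is radical. A minimal prime ideal $P$ of $\mathfrak{a}$ then has the form $(\mathfrak{a}:b)$. For $a \in P$ we have $b\vp(a)=\vp(b^qa) \in \mathfrak{a}$, so $P$ is compatible. Sums and intersections of compatible ideals are clearly compatible. By \cite[Corollary 3.2]{EH}, a family of radical ideals in an excellent local ring that is closed under sum, intersection, and primary decomposition is finite.
\end{proof}

\section{Pinching and Gluing}\label{Pinching}

In this section, we construct a finitely generated $\Fp$-algebra $B$ and show that it is Cohen--Macaulay at a distinguished maximal ideal.

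Let $L=\Fp[t^{\pm 1},y^{\pm 1},z^{\pm 1}]$. Define automorphisms $\sigma$ and $\tau$ of $L$, both fixing $t$, by
$$\sigma(y)=y^{-1}, \quad \sigma(z)=z, \qquad \tau(y)=t^{-2}y^{-1}, \quad \tau(z)=tyz.$$
They are involutions, and they permute the monomials of $L$. For $z_n=t^{n^2}y^nz$, we have
\begin{equation}\label{theta}
\sigma(z_n)=z_{-n} \quad \mbox{and} \quad \tau(z_n)=z_{1-n}.
\end{equation}
We work inside the ring $\Omega=L[u,v,w]/(vw)$, which we grade by $\mathbb{Z}^3$ using the degrees in $u$, $v$, and $w$. We let $\sigma$ and $\tau$ fix $u$, $v$, and $w$.

Let $C \subseteq L[u,v]$ be spanned by the monomials whose exponent vectors lie in the cone in $\mathbb{R}^5$ generated by the exponent vectors of
$$t, \quad yu, \quad y^{-1}u, \quad zu, \quad v, \quad zv, \quad tyzv.$$
Then $C$ is a normal affine semigroup ring of dimension five, and so it is Cohen--Macaulay by Hochster's theorem \cite{Ho72}. Its part of degree zero is $\Fp[t]$. Let $C_u$ be the subring spanned by the monomials of $C$ not involving $v$, and let $C_v$ be the subring spanned by those not involving $u$. The monomials of $C_u$ are the $t^ay^bz^cu^i$ with $a,c \geq 0$ and $|b|+c \leq i$. The monomials $t,v,zv,tyzv$ form a basis of the group of Laurent monomials in $t,y,z,v$. Therefore
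$$C_u=\Fp[t,u,yu,y^{-1}u,zu] \quad \mbox{and} \quad C_v=\Fp[t,v,z_0v,z_1v].$$
In particular, $\sigma$ acts on $C_u$ and $\tau$ acts on $C_v$. Put $s=(z-1)u$ and
$$S_u=\Fp[t,u,(y+y^{-1})u,s], \qquad S_v=\Fp[t,v,(z_0+z_1)v,z_0z_1v^2].$$
Both are polynomial rings in four variables. The element $yu$ satisfies a monic quadratic equation over $S_u$ whose other root is $y^{-1}u$, and similarly for $z_0v$ and $z_1v$ over $S_v$. It follows that
\begin{equation}\label{free}
C_u=S_u \oplus S_u\, yu \quad \mbox{and} \quad C_v=S_v \oplus S_v\, zv,
\end{equation}
that $S_u$ is the ring of $\sigma$-invariants of $C_u$, and that $S_v$ is the ring of $\tau$-invariants of $C_v$.

We now pinch $C$ along its two faces by defining
$$B_1=\{f \in C \, : \, f|_{v=0} \in S_u \mbox{ and } f|_{u=0} \in S_v\}.$$
Thus $B_1$ is spanned by $S_u$, $S_v$, and the monomials of $C$ that involve both $u$ and $v$. Next, let $J=(t,s)S_u$, and let $B_2=S_u[Jw]$ be its Rees algebra. We glue $B_1$ and $B_2$ along $S_u$ by defining
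$$B=B_1 \oplus \bigoplus_{l \geq 1}J^lw^l \subseteq \Omega.$$
Since $vw=0$, this is a graded subring of $\Omega$. Let $\m$ be the maximal ideal of $B$ generated by $t$ and the homogeneous elements of nonzero degree.

\begin{proposition}\label{CM}
The ring $B$ is a finitely generated $\Fp$-algebra, and $B_\m$ is Cohen--Macaulay of dimension five.
\end{proposition}

\begin{proof}
The rings $S_u$ and $S_v$ are quotients of $B_1$, and (\ref{free}) gives an exact sequence of $B_1$-modules
$$0 \longrightarrow B_1 \longrightarrow C \longrightarrow S_u \oplus S_v \longrightarrow 0.$$
Hence $C$ is a finite $B_1$-module. By the Artin--Tate lemma $B_1$ is finitely generated, and so is $B=B_1[tw,sw]$. The ring $B_2 \cong S_u[W_1,W_2]/(sW_1-tW_2)$ is a hypersurface of dimension five. Setting $w=0$ and setting $v=0$ give surjections from $B$ onto $B_1$ and $B_2$, and these fit in an exact sequence
$$0 \longrightarrow B \longrightarrow B_1 \oplus B_2 \longrightarrow S_u \longrightarrow 0.$$
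Localize both sequences at $\m$. The modules $C$ and $B_2$ have depth and dimension five, while $S_u$ and $S_v$ have depth four. By the depth lemma, first $B_1$ and then $B$ has depth and dimension five.
\end{proof}

\section{Approximate and Exact Splittings}\label{Splittings}

Throughout this section, $(T,M)$ is the completion of $B_\m$. We show that $t$ splits to every order in $T$, and then that no element of $M$ splits.

For a given $q$, let $\pi:\Omega \to \Omega$ be the $\Fp$-linear map that sends a monomial to its $q$th root if all of its exponents are divisible by $q$, and to zero otherwise. It is $p^{-e}$-linear, and it commutes with $\sigma$ and $\tau$. All of our maps have the form $f \mapsto \pi(gf)$ with $g \in L$. Such a map sends degree $q\delta$ to degree $\delta$ and kills the degrees that are not divisible by $q$. The first two lemmas give conditions under which it respects the two pieces of $B$.

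\begin{lemma}\label{toric}
There is a constant $\lambda$ with the following property. Suppose $\lambda(r+2)<q$, and let $g=t^ay^bz^c$ with $a \geq -1$, $|b| \leq r$, and $c \in \{0,1\}$. Then $\pi(gC) \subseteq C$.
\end{lemma}

\begin{proof}
The cone defining $C$ is cut out by finitely many inequalities $\ell \geq 0$, where each $\ell$ is a linear form with integer coefficients. We evaluate $\ell$ on a monomial through its exponent vector. Let $\lambda$ bound all of the numbers $|\ell(t)|$, $|\ell(y)|$, and $|\ell(z)|$. Since $\ell(t) \geq 0$, we have $\ell(g) \geq -\lambda(r+2)>-q$. If $f$ is a monomial of $C$ and $\pi(gf) \neq 0$, then $\ell(\pi(gf))=(\ell(g)+\ell(f))/q$ is an integer greater than $-1$. Hence $\pi(gf) \in C$.
\end{proof}

\begin{lemma}\label{rees}
Let $D=\Fp[y^{\pm 1},z,u]$, and let $\mathfrak{j}$ be the ideal $(t,z-1)$ of $D[t]$. For every $l \geq 1$, we have $S_u \cap \mathfrak{j}^l=J^l$ and $\pi(t^{-1}\mathfrak{j}^{ql+1}) \subseteq \mathfrak{j}^l$.
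\end{lemma}

\begin{proof}
Let $S_0=\Fp[u,(y+y^{-1})u,s]$, so that $S_u=S_0[t]$. An element of $S_0$ that is not divisible by $s$ does not vanish at $z=1$. Thus an element of $S_0$ is divisible by $(z-1)^j$ in $D$ if and only if it is divisible by $s^j$ in $S_0$. Comparing coefficients of powers of $t$ gives the first statement.

The ideal $\mathfrak{j}^{ql+1}$ is spanned by the elements $t^i(z-1)^jh$ with $i,j \geq 0$, $i+j \geq ql+1$, and $h \in D$. We have $\pi(t^{i-1}(z-1)^jh)=0$ unless $i-1=qk$ for some $k \geq 0$. In that case $j \geq q(l-k)$, and so the image lies in $t^k(z-1)^{\max(l-k,0)}D \subseteq \mathfrak{j}^l$.
\end{proof}

We can now truncate the theta series.

\begin{theorem}(The Approximation Theorem)\label{approx}
The element $t$ splits to every order in $T$.
\end{theorem}

\begin{proof}
Fix $N \geq 1$. Choose $q$ so large that $r=\lceil \sqrt{Nq}\, \rceil$ satisfies $\lambda(r+2)<q$. Define
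$$H=1-\sum_{n=-r}^{r}z_n \quad \mbox{and} \quad \vp(f)=\pi(t^{-1}Hf) \mbox{ for } f \in \Omega.$$
Each $z_n$ has exponent one in $z$, so $\vp(t)=\pi(H)=1$. We compute the image of each part of $B$.

By Lemma \ref{toric}, $\vp(C) \subseteq C$. Considering degrees, we see that $\vp$ preserves $C_u$, $C_v$, and the span of the monomials of $C$ involving both $u$ and $v$. By (\ref{theta}), $H$ is $\sigma$-invariant. Hence $\vp$ commutes with $\sigma$, and $\vp(S_u) \subseteq S_u$.

Since $z_0=z$, and $t$ divides $z_n$ in $D[t]$ for $n \neq 0$, we have $H \in \mathfrak{j}$. Lemma \ref{rees} now gives $\vp(J^{ql}) \subseteq S_u \cap \mathfrak{j}^l=J^l$. Thus $\vp$ preserves $\bigoplus_{l \geq 1}J^lw^l$.

It remains to consider $f \in S_v$. By (\ref{theta}), $H'=H+z_{-r}=1-\sum_{n=1-r}^{r}z_n$ is $\tau$-invariant, and
$$\vp(f)=\pi(t^{-1}H'f)-t^N\pi(t^{r^2-Nq-1}y^{-r}zf).$$
As $r^2 \geq Nq$, Lemma \ref{toric} applies to both terms. The first is a $\tau$-invariant element of $C_v$, and the second lies in $t^NC_v$. So $\vp(S_v) \subseteq S_v+t^NC_v$.

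Let $B'=B+C_v$. This is the ring obtained by omitting the condition $f|_{u=0} \in S_v$ in the construction of $B$. We have shown that $\vp(B) \subseteq B+t^NB'$. By (\ref{free}), $B'/B \cong C_v/S_v$ has no $t$-torsion, so $B \cap t^NB'=t^NB$. Therefore $\vp$ induces a $p^{-e}$-linear map
$$B \longrightarrow (B+t^NB')/t^NB' \cong B/t^NB \longrightarrow B/\m^N=T/M^N$$
that sends $t$ to $1$. This map factors through $B/(\m^N)^{[q]}=T/(M^N)^{[q]}$, and so it defines the required map on $T$.
\end{proof}

In contrast, an exact splitting would have to be exactly invariant under both involutions.

\begin{theorem}(The Nonsplitting Theorem)\label{nosplit}
No element of $M$ splits in $T$.
\end{theorem}

\begin{proof}
Since $F^e_*B$ is a finite $B$-module, we have $\Hom_T(F^e_*T,T)=T \otimes_B \Hom_B(F^e_*B,B)$. It is therefore enough to show that $\vp(\m) \subseteq \m$ for every $p^{-e}$-linear map $\vp:B \to B$.

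Suppose that $\vp(c) \notin \m$ for a homogeneous $c \in \m$ of degree $\delta \in \mathbb{Z}^3$. Replace $\vp$ by its homogeneous component that sends degree $\delta+q\epsilon$ to degree $\epsilon$, for all $\epsilon \in \mathbb{Z}^3$, and kills all other degrees. Then $\gamma=\vp(c)$ lies in $\Fp[t]$ and $\gamma(0) \neq 0$.

We first show that $\delta=0$. If $cb=0$ with $b \in B$, then $\gamma b=\vp(cb^q)=0$, and so $b=0$. Since $v$ and $tw$ are in $B$, it follows that $c$ involves neither $w$ nor $v$. Suppose $c$ has positive degree in $u$. Then $c(zv)^q$ and $uzv$ lie in $B$, and
$$u\,\vp(c(zv)^q)=\vp(c(uzv)^q)=\gamma uzv.$$
Hence $\gamma zv \in B$, which is impossible because $\gamma zv$ is not $\tau$-invariant. So $\delta=0$ and $c=tc'$ for some $c' \in \Fp[t]$. After replacing $\vp$ by $f \mapsto \vp(c'f)$, we may assume that $c=t$.

Now $\vp$ preserves $B_1$, which is the part of $B$ of degree zero in $w$. Inverting the monomials of $C$ that involve both $u$ and $v$ turns $B_1$ into $L[u^{\pm 1},v^{\pm 1}]$. The map $\vp$ extends to this localization, and it restricts in degree zero to a $p^{-e}$-linear map $\vp_0:L \to L$. Whenever $h \in L$ and $hu^{qi}v^{qj} \in B_1$, we have
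\begin{equation}\label{phizero}
\vp(hu^{qi}v^{qj})=\vp_0(h)u^iv^j.
\end{equation}
The ring $L$ is free over $L^q$ on the monomials with exponents in $\{0,\ldots,q-1\}$. It follows that there is a unique $G \in L$ with $\vp_0(h)=\pi(Gh)$ for all $h \in L$.

We claim that $G$ is fixed by $\sigma$ and $\tau$. Extend $\vp_0$ to $K=\Frac(L)$. If $h \in \Fp[t,y+y^{-1},z]$, then $hu^{qi} \in S_u$ for large $i$, and (\ref{phizero}) shows that $\vp_0(h)$ is $\sigma$-invariant. Every element of the fixed field $K^\sigma$ has the form $h/h_1^q$ with $h$ and $h_1$ in this polynomial ring, so $\vp_0(K^\sigma) \subseteq K^\sigma$. Thus the $p^{-e}$-linear maps $\vp_0$ and $\sigma\vp_0\sigma$ agree on $K^\sigma$. Since $K$ is separable over $K^\sigma$, it is spanned over $K^\sigma$ by $q$th powers, and so the two maps are equal. But $\sigma\vp_0\sigma(h)=\pi(\sigma(G)h)$ for $h \in L$, and hence $\sigma(G)=G$. The same argument, applied to $\Fp[t,z_0+z_1,z_0z_1]$ and $S_v$, gives $\tau(G)=G$.

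The automorphism $\tau\sigma$ sends $t^ay^bz^k$ to $t^{a+2b+k}y^{b+k}z^k$. This monomial has a finite orbit only when $b=k=0$. Since $G$ has finitely many terms, we conclude that $G \in \Fp[t^{\pm 1}]$.

Finally, consider the element
$$f=ts^{q-1}u=t(1+z+\cdots+z^{q-1})u^q \in J^q.$$
Because $G$ does not involve $z$, (\ref{phizero}) gives $\vp(f)=\vp_0(t)u=\gamma u$. On the other hand, $fw^q \in B$, and
$$t\,\vp(fw^q)=\vp((tw)^qf)=tw\,\vp(f).$$
So $\gamma uw=\vp(fw^q)$ lies in $B$, which means that $\gamma u \in J=(t,s)S_u$. This contradicts $\gamma(0) \neq 0$.
\end{proof}

Adjoining nodes raises the dimension without changing either conclusion.

\begin{corollary}\label{alldim}
For every $d \geq 5$, there is a Cohen--Macaulay complete local ring $(T_d,M_d)$ of dimension $d$, not a domain, such that some element of $M_d$ splits to every order but no element of $M_d$ splits.
\end{corollary}

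\begin{proof}
Let $T_5=T$. It has the required properties by Proposition \ref{CM}, Theorems \ref{approx} and \ref{nosplit}, and the relation $v \cdot tw=0$. Given $T_d$, let $T_{d+1}=T_d[[x_1,x_2]]/(x_1x_2)$, which is Cohen--Macaulay of dimension $d+1$. Its elements are uniquely written as series $\sum c_\mu \mu$, where $c_\mu \in T_d$ and $\mu$ runs over $1$ and the positive powers of $x_1$ and of $x_2$. If $\vp:T_d \to T_d/M_d^N$ is $p^{-e}$-linear with $\vp(t)=1$, then $\sum c_\mu\mu \mapsto \sum \vp(c_{\mu^q})\mu$ is a $p^{-e}$-linear map $T_{d+1} \to T_{d+1}/M_{d+1}^N$ sending $t$ to $1$.

If an element of $M_{d+1}$ splits, then so does some member of the generating set $M_d \cup \{x_1,x_2\}$. A zero divisor cannot split, since $cb=0$ and $\vp(c)=1$ give $b=\vp(cb^q)=0$. A splitting in $T_{d+1}$ of an element of $M_d$, restricted to $T_d$ and followed by the projection $T_{d+1} \to T_d$, is a splitting in $T_d$. So no element of $M_{d+1}$ splits.
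\end{proof}

\section{The UFD Theorem}\label{UFDSection}

We next construct a local UFD that has a given completion and avoids finitely many given prime ideals. The argument is Heitmann's \cite{Hei93}, arranged as in \cite[Section 4]{CL}. Versions in which one prime ideal is avoided appear in \cite{Loepp97} and \cite{LS}. We include the details because we must avoid several.

In this section, $(T,M)$ is any complete local ring of characteristic $p$ with $\depth T \geq 2$, and $\cG$ is a finite set of nonmaximal prime ideals of $T$ that contains $\Ass(T)$. We call a set \emph{small} if it is countable or has cardinality less than $|T/M|$. We use the following two results.

\begin{lemma}[\cite{Hei93}, Lemmas 2 and 3]\label{avoid}
Let $\cC$ be a small set of nonmaximal prime ideals of $T$, let $X$ be a small subset of $T$, and let $I$ be an ideal contained in no member of $\cC$. Then $I \not\subseteq \bigcup\{x+P \, : \, x \in X, \, P \in \cC\}$.
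\end{lemma}

\begin{proposition}[\cite{Hei94}, Proposition 1]\label{completion}
Let $(A,A \cap M)$ be a quasi-local subring of $T$. If $A \to T/M^2$ is onto and $IT \cap A=I$ for all finitely generated ideals $I$ of $A$, then $A$ is Noetherian with completion $T$.
\end{proposition}

The intermediate rings in the construction are a variant of Heitmann's N-subrings.

\begin{definition}
A \emph{$\cG$-subring} of $T$ is a small quasi-local subring $(R,R \cap M)$ that is a UFD and satisfies
\begin{enumerate}
\item $R \cap P=(0)$ for all $P \in \cG$, and
\item $R \cap P$ is principal whenever $P \in \Ass(T/rT)$ for some nonzero $r \in R$.
\end{enumerate}
We write $\cC(R)$ for the set of all prime ideals occurring in (1) or (2). An \emph{extension} of $R$ is a $\cG$-subring $S \supseteq R$ with $|S| \leq \max(\aleph_0,|R|)$ in which the prime elements of $R$ remain prime.
\end{definition}

\begin{remark}\label{principal}
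The nonzero elements of a $\cG$-subring $R$ are regular in $T$. Since $\depth T \geq 2$, the set $\cC(R)$ is a small set of nonmaximal prime ideals. Elements of $R$ with greatest common divisor $1$ cannot all lie in one member of $\cC(R)$. If $\rho$ is a prime element of $R$ and $P \in \Ass(T/\rho T)$, then $R \cap P=\rho R$, and so $\rho T \cap R=\rho R$. By induction on the number of prime factors, $aT \cap R=aR$ for every $a \in R$. In particular, nonassociate primes of $R$ remain nonassociate in an extension, and greatest common divisors are preserved.
\end{remark}

Our first lemma allows us to adjoin a sufficiently general solution of a linear equation.

\begin{lemma}\label{adjoin}
Let $R$ be a $\cG$-subring, let $a,b \in R$ be nonzero and relatively prime, and let $x,x' \in T$ satisfy $ax+bx' \in R$. Suppose that, for every $P \in \cC(R)$, the element $x+P$ is transcendental over $R/(R \cap P)$ if $b \notin P$, and $x'+P$ is transcendental over $R/(R \cap P)$ if $a \notin P$. Then some extension of $R$ contains $x$ and $x'$.
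\end{lemma}

\begin{proof}
In the total quotient ring of $T$, let $U_1=R[x][1/b]$, $U_2=R[x'][1/a]$, and $U=U_1 \cap U_2$. Taking $P \in \cG$ shows that $U_1$ and $U_2$ are polynomial rings over $R[1/b]$ and $R[1/a]$. So $U$ is a domain, and it contains $x$ and $x'$. No associated prime ideal of $T/b^nT$ contains $a$, and hence $U \subseteq T[1/a] \cap T[1/b]=T$.

Let $P \in \cC(R)$, and write $R \cap P=\rho R$, where $\rho$ is zero or prime. Let $f \in U \cap P$. If $b \notin P$, then the transcendence of $x+P$ gives $f \in \rho U_1$. If $b \in P$, then $\rho$ divides $b$ and is a unit of $U_1$, so again $f \in \rho U_1$. By symmetry $f \in \rho U_2$. Therefore $U \cap P=\rho U$.

Let $S=U_{U \cap M} \subseteq T$. By the previous paragraph, $S$ satisfies condition (1), and the prime elements of $R$ are prime in $S$. The nonunits of $S$ lie in $M$ and $\bigcap M^n=(0)$, so $S$ satisfies the ascending chain condition on principal ideals. Inverting the prime elements of $R$ turns $S$ into a localization of $\Frac(R)[x]$. By Nagata's criterion, $S$ is a UFD.

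To check condition (2), let $P \in \Ass(T/fT)$ for a nonzero $f \in S$. Then $\depth T_P=1$. If $P$ contains a nonzero $r \in R$, then $P \in \Ass(T/rT)$, and we have seen that $S \cap P$ is principal. Otherwise $S_{S \cap P}$ is a localization of $\Frac(R)[x]$, so $S \cap P$ has height one and is principal. The bound on $|S|$ is clear.
\end{proof}

\begin{lemma}\label{general}
Let $R$ be a $\cG$-subring and let $x_0,x_0' \in T$.
\begin{enumerate}
\item If $I$ is an ideal of $T$ contained in no member of $\cC(R)$, then some extension of $R$ contains an element of $x_0+I$.
\item If $a,b \in R$ are nonzero and relatively prime and $ax_0+bx_0' \in R$, then there is an $h \in T$ such that some extension of $R$ contains $x_0+bh$ and $x_0'-ah$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $P \in \cC(R)$, at most $\max(\aleph_0,|R|)$ elements of $T/P$ are algebraic over $R/(R \cap P)$. For (1), Lemma \ref{avoid} therefore gives $h \in I$ such that $x=x_0+h$ is transcendental modulo every $P \in \cC(R)$. Apply Lemma \ref{adjoin} with $a=b=1$ and $x'=-x$.

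For (2), the map $h \mapsto x_0+bh$ is injective on $T/P$ when $b \notin P$, and $h \mapsto x_0'-ah$ is injective on $T/P$ when $a \notin P$. So Lemma \ref{avoid} gives $h \in M$ for which $x_0+bh$ and $x_0'-ah$ satisfy the hypotheses of Lemma \ref{adjoin}.
\end{proof}

We now work toward the condition on finitely generated ideals in Proposition \ref{completion}.

\begin{lemma}\label{close}
Let $R$ be a $\cG$-subring, let $a_1,\ldots,a_n \in R$ be nonzero, and let $c \in (a_1,\ldots,a_n)T \cap R$. Then $c \in (a_1,\ldots,a_n)S$ for some extension $S$ of $R$.
\end{lemma}

\begin{proof}
We induct on $n$. Remark \ref{principal} settles the case $n=1$, and it allows us to divide by a common factor and assume that $\gcd(a_1,\ldots,a_n)=1$. Let $a=\gcd(a_1,\ldots,a_{n-1})$ and $I=(a_1/a,\ldots,a_{n-1}/a)R$. Write $c=ax_0+a_nx_0'$ with $x_0 \in IT$ and $x_0' \in T$.

By Lemma \ref{general}(2), there are $h \in T$ and an extension $R_1$ of $R$ containing $x=x_0+a_nh$ and $x'=x_0'-ah$. The generators of $I$ have greatest common divisor $1$ in $R_1$. So, by Lemma \ref{general}(1), some extension $R_2$ of $R_1$ contains an element $h'$ of $h+IT$. Then $x-a_nh' \in IT \cap R_2$. By induction, $x-a_nh' \in IS$ for some extension $S$ of $R_2$, and
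$$c=a(x-a_nh')+a_n(ah'+x') \in (a_1,\ldots,a_n)S. \qedhere$$
\end{proof}

\begin{lemma}\label{union}
Let $U$ be the union of a chain of $\cG$-subrings such that the prime elements of each member are prime in all larger members. Then these elements are prime in $U$, and $U$ has all of the properties of a $\cG$-subring except possibly smallness.
\end{lemma}

\begin{proof}
A divisibility relation in $U$ holds in some member of the chain, and so prime elements of members are prime in $U$. It follows that $U$ is a quasi-local UFD, and condition (1) is clear. Let $P \in \Ass(T/rT)$, where $r$ is a nonzero element of a member $R$, and write $R \cap P=\rho R$. For every larger member $S$, the ideal $S \cap P$ is a principal prime ideal containing the prime element $\rho$, so it is $\rho S$. Hence $U \cap P=\rho U$.
\end{proof}

\begin{theorem}(The UFD Theorem)\label{UFD}
There is a local UFD $A \subseteq T$ with completion $T$ such that $A \cap P=(0)$ for all $P \in \cG$.
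\end{theorem}

\begin{proof}
Call a subring $S$ of $T$ \emph{closed} if $IT \cap S=I$ for all finitely generated ideals $I$ of $S$. We first show that every $\cG$-subring $R$ has a closed extension. There are at most $\max(\aleph_0,|R|)$ pairs $(I,c)$ with $I$ a finitely generated ideal of $R$ and $c \in IT \cap R$. Well-order them and apply Lemma \ref{close} to each in turn, using Lemma \ref{union} at limit stages. This yields an extension $R'$ such that $IT \cap R \subseteq IR'$ for all such $I$. The union of the chain $R \subseteq R' \subseteq R'' \subseteq \cdots$ is a closed extension of $R$.

Let $\kappa=|T/M^2|$, which is finite or equal to $|T/M|$, and list the cosets of $M^2$ as $x_\alpha+M^2$ for $\alpha<\kappa$. Start with the $\cG$-subring $R_0=\Fp$. Given $R_\alpha$, use Lemma \ref{general}(1) with $I=M^2$, followed by the previous paragraph, to obtain a closed extension $R_{\alpha+1}$ that meets $x_\alpha+M^2$. At limit ordinals take unions. For $\alpha<\kappa$ we have $|R_\alpha| \leq \max(\aleph_0,|\alpha|)$, so $R_\alpha$ is small and the recursion can continue.

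Let $A=\bigcup_{\alpha<\kappa}R_{\alpha+1}$. By Lemma \ref{union}, $A$ is a quasi-local UFD that meets each member of $\cG$ in $(0)$. It maps onto $T/M^2$, and it is closed because it is the union of a chain of closed subrings. Proposition \ref{completion} completes the proof.
\end{proof}

\section{The Main Results}\label{MainResults}

We now apply The UFD Theorem to the set of nonmaximal compatible prime ideals. The resulting ring is used for both of our main results.

\begin{theorem}\label{transfer}
Let $(T,M)$ be a complete local ring with $\depth T \geq 2$ in which $1$ splits. Then there is a local UFD $A$ with completion $T$ such that
\begin{enumerate}
\item $A_P$ is strongly $F$-regular for every nonmaximal prime ideal $P$ of $A$,
\item if some element of $M$ splits to every order, then $A$ is $F$-regular, and
\item if some element of $M$ splits, then $A$ is strongly $F$-regular.
\end{enumerate}
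\end{theorem}

\begin{proof}
Let $\cG$ be the set of nonmaximal compatible prime ideals of $T$. By Lemma \ref{finite}, $\cG$ is finite, and it contains $\Ass(T)$ because the zero ideal is compatible. Let $A$ be given by Theorem \ref{UFD}.

Fix a nonzero $c \in A$. Let $\mathfrak{c}$ be the set of finite sums $\sum \vp_i(c)$, where each $\vp_i:T \to T$ is $p^{-e_i}$-linear for some $e_i$. This is an ideal, and it is compatible because such maps can be composed. If $\vp$ is $p^{-e}$-linear with $\vp(1)=1$, then $f \mapsto \vp(c^{q-1}f)$ sends $c$ to $c$, and so $c \in \mathfrak{c}$. Thus $\mathfrak{c}$ is contained in no member of $\cG$. By Lemma \ref{finite}, $M \subseteq \mathfrak{c}$.

(1) Choose a prime ideal $Q$ of $T$ lying over $P$. Since $Q \neq M$, there are an $e$ and a $p^{-e}$-linear map $\vp:T \to T$ with $\vp(c) \notin Q$. Localizing $\vp$ shows that the map $T_Q \to F^e_*T_Q$ sending $1$ to $c$ is split. Its composition with the faithfully flat map $A_P \to T_Q$ is pure. This composition factors through the map $A_P \to F^e_*A_P$ sending $1$ to $c$, which is therefore pure. Every nonzero element of $A_P$ is a unit times such a $c$, so $A_P$ is strongly $F$-regular.

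(2) Suppose $b \in M$ splits to every order, and write $b=\sum\vp_i(c)$. If $\psi:T \to T/M^N$ is $p^{-e}$-linear with $\psi(b)=1$, then $\psi\vp_i(c)$ is a unit for some $i$. Hence $c$ splits to every order. By Lemma \ref{criterion}(2), $A$ is weakly $F$-regular. By (1), so are its localizations at all other prime ideals, and $A$ is $F$-regular.

(3) The same argument with $\psi:T \to T$ shows that $c$ splits, and Lemma \ref{criterion}(1) applies.
\end{proof}

A weakly $F$-regular local ring of dimension at most one is regular, and so our first main result only needs to address dimension at least two.

\begin{theorem}\label{Characterization}
Let $(T,M)$ be a complete local ring of characteristic $p$ with $\dim T \geq 2$. The following are equivalent.
\begin{enumerate}
\item $T$ is the completion of a weakly $F$-regular local ring.
\item $T$ is the completion of an $F$-regular local UFD that is strongly $F$-regular at every nonmaximal prime ideal.
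\item $\depth T \geq 2$, and some element of $M$ splits to every order.
\end{enumerate}
Moreover, $T$ is the completion of a strongly $F$-regular local domain if and only if $\depth T \geq 2$ and some element of $M$ splits. In this case the domain can be chosen to be a UFD.
\end{theorem}

\begin{proof}
Suppose $T$ is the completion of a weakly $F$-regular local ring $A$. Then $A$ is a normal domain, so $\depth T=\depth A \geq 2$. By Lemma \ref{criterion}, any nonzero nonunit of $A$ splits to every order, and it splits if $A$ is strongly $F$-regular. This shows that (1) implies (3), and it proves one direction of the last statement. If (3) holds, then $1$ splits by Lemma \ref{criterion}(3). So Theorem \ref{transfer} gives (2), as well as the other direction of the last statement. Clearly (2) implies (1).
\end{proof}

By Corollary \ref{alldim}, the two classes of complete local rings in Theorem \ref{Characterization} are different. This gives our second main result.

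\begin{theorem}\label{Main}
For every prime $p$ and every $d \geq 5$, there is a Cohen--Macaulay local UFD $A$ of characteristic $p$ and dimension $d$ that is $F$-regular but not strongly $F$-regular. More precisely,
\begin{enumerate}
\item every ideal of every localization of $A$ is tightly closed,
\item $A_P$ is strongly $F$-regular for every nonmaximal prime ideal $P$, and
\item for every nonunit $c \in A$ and every $e$, the map $A \to F^e_*A$ sending $1$ to $c$ is not pure.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $T_d$ be the ring in Corollary \ref{alldim}. By Theorem \ref{Characterization}, it is the completion of a local UFD $A$ satisfying (1) and (2). Since $T_d$ is Cohen--Macaulay of dimension $d$, so is $A$. No element of $M_d$ splits, and so (3) follows from Lemma \ref{criterion}(1).
\end{proof}

\begin{remark}
The completion of an excellent normal local domain is a domain, and $T_d$ is not. So the rings in Theorem \ref{Main} are not excellent, and no other choice of $F$-regular ring with completion $T_d$ can be excellent.
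\end{remark}

\end{document}
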